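\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\sO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\fF}{\mathfrak F}
\newcommand{\oM}{\overline M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
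\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fgmod}{mod}
\DeclareMathOperator{\sh}{sh}

\title{A geometric Langlands correspondence for difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rains conjectured that moduli spaces of elliptic and $q$-difference equations satisfy a discrete version of the geometric Langlands correspondence, and proved this when the moduli space is a surface. We prove the classical (as opposed to quantum) form of the conjecture in every dimension, for equations of any order with nonresonant singularities and generic step. We construct a noetherian abelian category of systems of difference equations in several variables, show that it is a noncommutative deformation of the corresponding Hitchin system, and show that it is derived equivalent to the moduli space.
\end{abstract}

\section{Introduction}

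Our aim is to find out what becomes of the geometric Langlands correspondence when differential equations are replaced by difference equations. In the differential case, Hitchin's moduli space has two deformations: a commutative one, the moduli space of connections, and a noncommutative one, the category of $D$-modules on the stack of bundles. The correspondence (now a theorem in the unramified case \cite{GR}) says that Fourier--Mukai duality along the Hitchin fibration extends to an equivalence between them.

Rains \cite{R} has provided the commutative half of this picture for difference equations. Let $X$ be a smooth projective rational surface over an algebraically closed field $k$ of characteristic $0$, and let $Q$ be an anticanonical curve such that $S:=\Pic^0(Q)$ is an elliptic curve or $\mathbb G_m$. Then $X$ has a noncommutative deformation $X_q$ for each $q\in S$. Sheaves of dimension $1$ on $X_q$ which are disjoint from $Q$ correspond to symmetric elliptic difference equations, respectively $q$-difference equations, of step $q$. The surface and the Chern class $D$ of the sheaf record the order and the singularities \cite[Ch.~19]{R}.

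Fix a primitive nef class $D$ with $\sO_Q(D)\cong\sO_Q$, and write $D^2=2g-2$. We call $D$ \emph{nonresonant} if $\sO_Q(D')$ is non-torsion whenever $D'$ and $D-D'$ are nonzero and effective on some $X_q$. This holds if the multiples of $D$ are the only classes with torsion restriction to $Q$, which is the very general case. The sheaves disjoint from $Q$ with Chern class $D$ and Euler characteristic $0$ have a moduli space $M_q$ of dimension $2g$, and $M_1$ is a family of compactified Jacobians, the discrete Hitchin system. For instance, on a blowup of $\mathbb P^1\times\mathbb P^1$, the class
\[
D=ns+af-e_1-\dots-e_{2n+2a}\qquad(a\ge n\ge2)
\]
gives equations of order $n$ with simple singularities, and $g=(n-1)(a-1)$. The case $n=2$ is that of the discrete Garnier systems.

Rains conjectures \cite[\S18.1 and Ch.~20]{R} that the symplectic structure of $M_1$ is the limit of a noncommutative deformation with parameter in $S$, and that the autoequivalences of $M_1$ extend to derived equivalences between the various deformations. He proves this for $g=1$, where $M_1$ is an open part of $X$ and the deformation is $X_q$ itself. A similar correspondence for $q$-connections was proposed on physical grounds by Elliott and Pestun \cite{EP}. For $g>1$, the first difficulty is to say what the noncommutative side is, since $M_1$ is not presented as a cotangent bundle.

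Our answer is modelled on the way Drinfeld and Laumon \cite{Dr,La} build automorphic sheaves by descent from symmetric powers. Fix $d\ge2g-1$ and let $K=k(S)$, so that $q\in S(K)$ is the generic step. The symmetric power $\Sym^dX_q$ has an explicit coordinate algebra, whose modules are symmetric systems of difference equations in $d$ variables. At a torsion point $t\in S$, the complement of $Q$ in $X_t$ is an Azumaya algebra on a commutative surface $U$, and a module has \emph{specializations} at $t$, which are twisted sheaves on $\Hilb^d(U)$. The subschemes lying on a spectral curve form a subvariety $Y\subset\Hilb^d(U)$, with an Abel--Jacobi map to a family $J$ of compactified Jacobians. The \emph{automorphic category} $\Aut_d$ consists of the modules that, for every $t$, have a specialization which near $Y$ is pulled back from $J$, modulo those whose specializations miss $Y$ (Definition~\ref{def:aut}). It is thus a quantum Hamiltonian reduction of $\Sym^dX_q$, and its definition does not involve the moduli space of equations. Write $M/S$ for the family of moduli spaces and $\cE$ for the (suitably normalized) universal sheaf.

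\begin{thm}\label{thm:main}
Suppose that $D$ is nonresonant.
\begin{itemize}
\item[(a)] The category $\Aut_d$ is abelian and noetherian, and $F\mapsto R\Gamma(M_K,F\otimes\cE^{\boxtimes d})$ induces an equivalence
\[
D^b\coh M_K\ \cong\ D^b\Aut_d .
\]
It takes the structure sheaf of the point given by an equation $E$ to $E^{\boxtimes d}$. The resulting $t$-structure on $D^b\coh M_K$ does not depend on $d$.
\item[(b)] Let $R$ be the local ring of $S$ at a torsion point $t$. Then $D^b\coh M_R$ has a bounded $t$-structure whose heart has generic fiber $\Aut_d$ and special fiber a category $\coh(J,\beta)$ of twisted sheaves. For $t=1$ the special fiber is $\coh M_1$. The resulting equivalence $D^b\coh M_t\cong D^b\coh(J,\beta)$ is Arinkin's Fourier--Mukai transform.
\item[(c)] Every object of $\Aut_d$ has an $R$-flat model in this heart, and every object of the special fiber is a quotient of an $R$-flat object. The bivector of the deformation is a nonzero constant multiple of the inverse of the symplectic form of $J$.
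\end{itemize}
\end{thm}

In other words, $\Aut_d$ is a noncommutative deformation of the Hitchin system, and duality along the Hitchin fibration extends to an equivalence between it and the moduli space of equations. The parameter is not formal. If $k\subset\mathbb C$, then any complex step which is not defined over $k$ gives an embedding of $K$ in $\mathbb C$, so the theorem concerns very general complex steps.

\begin{rem}
Forgetting part of the equivariance, the functor for $d+1$ is the functor for $d$ applied to $F\otimes\cE$. The identity $E^{\boxtimes(d+1)}=E^{\boxtimes d}\boxtimes E$ is then the Hecke eigensheaf property, in the form it takes on symmetric powers. Part (a) says that these eigensheaves give a complete spectral decomposition of $\Aut_d$. In particular, distinct ones are orthogonal, and the $\Ext$ algebra of $E^{\boxtimes d}$ is the exterior algebra of $\Ext^1(E,E)$.
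\end{rem}

We do not prove the whole conjecture. It also predicts a two-parameter family with an action of a congruence subgroup of $\mathrm{SL}_2(\mathbb Z)$, the analogue of \emph{quantum} geometric Langlands. We treat only the equivalence between the two coordinate axes. Nor do we treat resonant singularities or special non-torsion steps.

Several ingredients come from earlier work. At $t=1$ the equivalence is due to Arinkin \cite{Ar}, and we use his construction as well as his theorem; twisted versions appear in \cite{Gr,HS}. The torsion points play the role that primes play in \cite{BB,Gr} and in Kontsevich's arithmetic supports \cite{Ko}. Extensions of Fourier--Mukai transforms to \emph{formal} deformations were studied in \cite{BBP,To}, and a $q$-deformed Langlands duality for conformal blocks in \cite{AFO}. The vanishing in Lemma~\ref{lem:cons} goes back to Deligne in the case of local systems, and is the computation by which Krug \cite{Kr2} embeds derived categories of moduli spaces in symmetric powers. Proposition~\ref{prop:loc} is an analogue of the localization theorems of \cite{GS,KR}. What is new is the passage to a non-torsion step, where $X_q$ has no center and $M_q$ has no Hitchin fibration.

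Section~\ref{sec:surf} collects what we need from \cite{R}, and Section~\ref{sec:tors} describes the situation at a torsion point. In Section~\ref{sec:def} we show that $t$-structures on a special fiber spread to the torsion objects of a deformation, which lets us define $\Aut_d$ in Section~\ref{sec:aut}. Section~\ref{sec:equiv} proves (a), and Section~\ref{sec:limit} proves (b) and (c).

\section{Surfaces and moduli spaces}\label{sec:surf}

All derived categories are dg-enhanced, and $D(-)$ is the unbounded quasicoherent derived category. Choose a blowdown structure on $X$ for which $D$ lies in the fundamental chamber \cite[\S5.3]{R}. We use the following facts about the resulting family of noncommutative surfaces over $S$.

\begin{itemize}
\item[(R1)] \cite[\S\S11.4, 12.3, 13.1, 17.2]{R} The family has a full exceptional collection over $S$, and its N\'eron--Severi lattice is $\Pic(X)$. The Serre functor is $\theta[2]$, with $\theta E=E(-Q)$. An object of rank $0$, Chern class $D'$ and Euler characteristic $\chi$ has
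\begin{equation}\label{eq:det}
\det(E|_Q)\cong\sO_Q(D')\otimes q^{\chi}.
\end{equation}
There is one line bundle with each Chern class, and the line bundles are exactly the torsion-free sheaves $L$ of rank $1$ with $\chi(L,L)=1$.

\item[(R2)] \cite[Ch.~10, \S\S14.1, 14.3]{R} For $t$ torsion, $\coh X_t=\coh\cA$, where $\cA$ is a maximal order of some degree $r$ on a smooth rational surface $Z$. It is Azumaya on the complement $U$ of the support $Q'$ of $\sO_Q$. At the generic point of any curve of $Z$, the simple $\cA$-module has dimension $r$. There is an isometry $\NS(X_t)\cong\NS(Z)$, preserving the canonical class and the effective cone, under which direct and inverse image are multiplication by $r$. For $t=1$ we have $Z=X$.

\item[(R3)] \cite[\S\S16.2, 17.1]{R} There is a class $A$, ample on all fibers, such that the line bundles $L_n=\sO(-nA)$ satisfy $\Ext^{>0}(L_n,L_m)=0$ for $n\ge m$. Given a noetherian family of sheaves $E$, we may also arrange that $\Ext^{>0}(L_n,E)=0$ for $n\ge1$.

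\item[(R4)] \cite[\S\S18.2, 18.3, 18.5]{R} Consider sheaves $E$ of rank $0$ with $c_1(E)=D$ and $\chi(E)=0$. As $D$ is primitive, there is a line bundle $L_*$ with $\chi(L_*,E)=1$. Call $E$ stable if $\chi(L_*,-)$ is positive on its nonzero quotients. Stable sheaves are pure and have a fine moduli space, projective over $S$. Its open subscheme $M$ defined by $E|_Q=0$ is smooth over $S$ of relative dimension $2g$ at the generic point and the torsion points of $S$, with nonempty fibers there.
\end{itemize}

In (R4), the construction of the moduli space from Quot schemes works over a noetherian base. Smoothness holds because the fibers are smooth and their points extend to \'etale-local sections. The two exceptions to the existence result in \cite[\S18.5]{R} are excluded by nonresonance.

Let $\oM$ be the closure of $M$, and apply (R3) to the universal sheaf $\cE$ on $\oM$. Twisting $\cE$ by a line bundle on the moduli space, we may assume
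\begin{equation}\label{eq:norm}
\det R\Hom(L_*,\cE)\cong\det R\Hom(\sO,\cE).
\end{equation}

The following constructions commute with base change, and we use them over $K$, over $R$ and over $k$. Let $\cS$ be the $S_d$-equivariant $d$-th tensor power of the derived category of the noncommutative surface. By (R1), it is smooth and proper. Define $\cS^\circ$ in the same way, after dividing the derived category by the localizing subcategory generated by the objects $L|_Q$, for $L$ a line bundle. Let $\bA$ be the linear category with objects $n\ge1$ and morphisms
\[
\bA(n,m)=\Hom(L_n,L_m)^{\otimes d}\rtimes S_d .
\]
(Morphisms of line bundles are difference operators, so $\bA$ consists of difference operators in $d$ variables and permutations.) Write $\Mod\bA$ and $\fgmod\bA$ for all, respectively finitely generated, right modules, and $P_n$ for the representable ones. By (R3), there is an adjoint pair of continuous functors
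\[
\sh:D(\Mod\bA)\rightleftarrows\cS:\Gamma_*,
\]
in which $\sh P_n$ is the equivariant object induced from $L_n^{\boxtimes d}$.

The functor $\phi:D(M)\to\cS$, $F\mapsto R\Gamma(M,F\otimes\cE^{\boxtimes d})$, has a left adjoint $\phi^L$, given on compact objects by $G\mapsto R\Hom(G,\cE^{\boxtimes d})^\vee$. Since $\cE|_Q=0$, the adjoint factors through $\cS^\circ$, and we use the same letters for the induced adjoint pair between $D(M)$ and $\cS^\circ$. Put $\Phi=\Gamma_*\phi$ and $\Phi^L=\phi^L\sh$. Then
\[
W_n:=\Phi^LP_n=\bigl(\Hom(L_n,\cE)^\vee\bigr)^{\otimes d}
\]
is a vector bundle on $M$.

\begin{lem}\label{lem:cons}
If $F\in D(M_K)$ and $\phi^L\phi F=0$, then $F=0$.
\end{lem}

\begin{proof}
The kernel of $\phi^L\phi$ is a perfect complex on $M_K\times M_K$. Its fiber at $(E,E')$ is dual to the graded symmetric power $\Sym^dR\Hom(E,E')$, so lies in degrees $\le0$. If $E\not\cong E'$, then stability and $\theta E\cong E$ show that $R\Hom(E,E')$ is concentrated in degree $1$, of dimension $D^2<d$. Hence the kernel is supported on the diagonal. The counit, a map from the kernel to $\sO_\Delta$, is nonzero at each point of the diagonal, since it is dual to the identity of $E^{\boxtimes d}$. Its cone $\mathcal J$ therefore lies in degrees $\le-1$.

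Convolution of kernels supported on the diagonal is right exact, so the convolution power $\mathcal J^{*N}$ lies in degrees $\le-N$. As $M_K$ is smooth, the natural map $\sO_\Delta\to\mathcal J^{*N}$ vanishes for large $N$. But if $\phi^L\phi F=0$, this map induces an isomorphism on $F$.
\end{proof}

\section{Torsion steps}\label{sec:tors}

Fix a torsion point $t$, let $R$ be its local ring, and let $\hbar$ be a uniformizer. We regard $\cA|_U$-modules as sheaves twisted by a Brauer class $\alpha$. Then $\cS^\circ_t$ is the derived category of $S_d$-equivariant twisted sheaves on $U^d$.

\begin{lem}\label{lem:noeth}
The categories $\fgmod\bA_t$, $\fgmod\bA_R$ and $\fgmod\bA_K$ are noetherian. The functor $\sh:D(\Mod\bA_t)\to\cS^\circ_t$ is $t$-exact and preserves finite generation. For every $G\in\cS_R$, the counit $\sh\Gamma_*G\to G$ becomes an isomorphism in $\cS^\circ_t$. If $G$ is compact, then $\Gamma_*G\in D^b\fgmod\bA_R$.
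\end{lem}

\begin{proof}
By (R1) and (R2), on $X_t$ we have $L_{n+r}\cong L_n\otimes\sO_Z(-A)$, and $A$ is ample on $Z$. Thus $\bA_t$ is periodic and finite over the homogeneous coordinate ring of $Z^d$. The $L_n$ are locally free of rank $1$ as twisted sheaves on $U$, and $\sh$ is the usual sheafification. The statements at $t$ are now Serre's theorems. The claim about the counit passes from compact objects to all objects by continuity.

Each graded piece of $P_m$ over $R$ is a finite free $R$-module, and the associated graded module for the $\hbar$-adic filtration is $P_{m,t}[\hbar]$, which is noetherian. So $P_m$ is noetherian, by Nakayama's lemma in each degree. For $G$ compact, each graded piece of $\Gamma_*G$ is a perfect complex over $R$, and $H^j(\Gamma_*G)/\hbar$ embeds in $H^j(\Gamma_*G_t)$. The last claim follows from Nakayama's lemma in the same way.
\end{proof}

By (R2), the Fitting cycle on $Z$ of a $1$-dimensional $\cA$-module $E$ is $r$ times a divisor of class $c_1(E)$. We call this divisor the \emph{spectral curve} of $E$. Taking $E=\sO_Q$ shows that $Q'$ is the support of an anticanonical divisor, so is connected.

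\begin{lem}\label{lem:curves}
The curves in $|D|$ on $Z$ which are disjoint from $Q'$ form an affine space $B$ of dimension $g$. Each such curve $C$ is integral of arithmetic genus $g$, and $\sO_C(D)\cong\omega_C$. \'Etale locally on $B$, the space $M_t$ is the relative compactified Jacobian.
\end{lem}

\begin{proof}
Since $M_t$ is nonempty, $\sO_Z(D)$ is trivial on $Q'$. A section therefore vanishes on $Q'$ either identically or nowhere, so $B$ is the complement of a hyperplane. Adjunction gives $\sO_C(D)\cong\omega_C$. Every integral curve in $Z$ is the spectral curve of some sheaf, by (R2). If $C$ were not integral, one of its components would give a sheaf disjoint from $Q$, and its Chern class would contradict nonresonance, by \eqref{eq:det}. The genus and the dimension follow.

Thus $M_t$ classifies twisted torsion-free sheaves of rank $1$ and Euler characteristic $0$ on these curves. Finally, $\alpha$ becomes trivial on the universal curve \'etale locally on $B$. Indeed, it comes from $H^2(\mu_r)$, and by proper base change the latter is locally generated by the class of a section of the smooth locus.
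\end{proof}

Let $H=\Hilb^d(U)$, and let $\sigma:I\to U^d$ and $\psi:I\to H$ be the maps from the isospectral Hilbert scheme. By \cite{Ha}, $\psi$ is finite and flat. Let $\delta$ be the determinant of the tautological bundle $\sO^{[d]}$. In the absence of twisting, the functor
\[
\Theta(G)=(\psi_*L\sigma^*G)^{\mathrm{sign}}\otimes\delta^{-1}
\]
is an equivalence from the equivariant derived category of $U^d$ to $D(H)$, linear over $\Sym^dU$ \cite{BKR,Ha,Kr1}. Any finite subset of $U$ has an \'etale neighborhood that splits $\alpha$. Two splittings differ by a line bundle $\ell$, and $\ell^{\boxtimes d}$ descends to a line bundle $\ell^{(d)}$ on the symmetric power. So $\alpha^{\boxtimes d}$ descends to a gerbe $\alpha^{(d)}$ on $\Sym^dU$, and by descent we obtain an equivalence
\[
\Theta:\cS^\circ_t\cong D(H,\alpha^{(d)}).
\]
It takes vector bundles to vector bundles, and it is $t$-exact away from the diagonals.

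Let $Y$ be the relative Hilbert scheme of $d$ points on the curves of $B$, and let $J$ be their relative compactified Jacobian of degree $d$. Then $J$ is smooth, by Lemma~\ref{lem:curves}. Since $d>2g-2$, the Abel--Jacobi map $\pi:Y\to J$, $\xi\mapsto I_\xi^\vee$, is a $\mathbb P^{d-g}$-bundle \cite{AK}. Also, $I_\xi(D)$ has negative degree on $C$, so $C$ is the only member of $|D|$ containing $\xi$, even to first order. Hence $i:Y\to H$ is a locally closed embedding. It is \emph{affine}, because $Y$ is closed in $H\times B$. We write $\pi_!$ for the left adjoint of $\pi^*$, and ``near $Y$'' means on some open neighborhood of $Y$ in $H$.

We now recall Arinkin's results \cite[Theorems A, C and \S4.1]{Ar}, which hold in families. Consider a family of integral curves on a smooth surface, with a section of the smooth locus. Let $\cE_0$ be the universal sheaf on the degree $0$ compactified Jacobian, rigidified along the section. Then $\Theta(\cE_0^{\boxtimes d})$ is a sheaf on the relative Hilbert scheme, namely the pullback of a Poincar\'e sheaf $\overline P$ by the Abel--Jacobi map. This sheaf is flat and fiberwise Cohen--Macaulay over each factor, and it is the kernel of an equivalence. The inverse has kernel $\overline P{}^\vee[g]$, up to a line bundle on the base.

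\begin{prop}\label{prop:arinkin}
There are a gerbe $\beta$ on $J$, an isomorphism $\pi^*\beta\cong i^*\alpha^{(d)}$, and an equivalence $\fF:D(M_t)\to D(J,\beta)$ such that
\[
\Theta\phi_t\cong i_*\pi^*\fF .
\]
The $t$-structure induced by $\fF$ on $D(M_t)$ does not depend on $d$. If $t=1$, then $J\cong M_1$ and $\beta$ is trivial.
\end{prop}

\begin{proof}
\'Etale locally on $B$, choose a section of the smooth locus of the universal curve, and an invertible twisted sheaf $\ell$ on that curve with Euler characteristic $0$ as an $\cA$-module. Then $\cE=\cE_0\otimes\ell\otimes\lambda$ for a line bundle $\lambda$ on $M_t$. By Arinkin's result,
\[
\Theta(\cE^{\boxtimes d})\cong\ell^{(d)}\otimes(\pi\times1)^*\overline P\otimes\lambda^d .
\]
Two choices of $\ell$ differ by a line bundle of degree $0$, so the corresponding $\ell^{(d)}$ differ by a pullback from $J$. These pullbacks define $\beta$. For a $\beta$-twisted sheaf, $\pi^*$ then means the usual pullback tensored with $\ell^{(d)}$. As $\pi^*$ is fully faithful, the sheaves $\overline P\otimes\lambda^d$ glue to a twisted kernel on $J\times_BM_t$. The resulting functor $\fF$ is an equivalence, because it is one locally on $B$.

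Locally, both sides of \eqref{eq:norm} are determinants of cohomology of $\cE_0\otimes\lambda$ twisted by vector bundles of rank $r$. So \eqref{eq:norm} expresses $\lambda$ as a product of powers of restrictions of $\cE_0$ to sections of the smooth locus. Thus $\lambda$ is the Poincar\'e bundle at a section of the Jacobian, and tensoring $\overline P$ with $\lambda^d$ amounts to a translation of $J$. This gives independence of $d$.

For $t=1$, twisting by a line bundle on $X$ identifies $J$ with $M_1$. Hence $J$ has a universal family, $Y$ is the projectivization of a vector bundle, and $\pi^*$ is injective on Brauer groups.
\end{proof}

In particular, $\Theta\phi_t\fF^{-1}$ is $t$-exact, and $\fF\phi^L_t=\pi_!Li^*\Theta$. Define $\overline\phi$ in the same way as $\phi$, using $\oM$ in place of $M$. It takes bounded coherent complexes to compact objects of $\cS$, since $\oM$ is proper and $\cS$ is smooth.

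\begin{lem}\label{lem:fiber}
\begin{itemize}
\item[(a)] Each $\fF(W_{n,t})$ is a twisted vector bundle.
\item[(b)] For $G\in\coh(J,\beta)$, the complex $\pi_!Li^*i_*\pi^*G$ lies in degrees $\le0$. Its $H^{-1}$ vanishes, and the counit identifies its $H^0$ with $G$.
\item[(c)] There is a closed set $\partial\subset H$, disjoint from $Y$, which contains the support of $\Theta((\overline\phi T)_t)$ for every $T\in D^b\coh\oM_R$ supported on $\oM\setminus M$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $\fF W_{n,t}=\pi_!i^*V$, where $V=\Theta\sh P_n$ is a vector bundle. For $a\in J$, it follows that $R\Hom(\fF W_{n,t},\sO_a)=R\Gamma(\pi^{-1}(a),V^\vee)$ lies in degrees $\ge0$. The same complex is $R\Hom(W_{n,t},\fF^{-1}\sO_a)$. Here $W_{n,t}$ is a vector bundle, and $\fF^{-1}\sO_a$ is a sheaf of dimension $g$ placed in degree $-g$. So the complex also lies in degrees $\le0$.

(b) The subvariety $Y\subset H\times B$ is the zero locus of a section of the tautological bundle $\sO(D)^{[d]}$, and is smooth of the expected dimension. So the normal bundle $N$ of $i$ is the cokernel of $H^0(\omega_C)\to H^0(\omega_C|_\xi)$, which is the kernel of $H^1(I_\xi\otimes\omega_C)\to H^1(\omega_C)$. On a fiber $P$ of $\pi$, Serre duality and the Euler sequence identify this kernel with $\Omega_P$. Now $Li^*i_*\pi^*G$ has a filtration with subquotients $\pi^*G\otimes\wedge^jN^\vee[j]$. Applying $\pi_!$ to the $j$-th one gives $G\otimes(R\pi_*\wedge^jN)^\vee[j]$, which lies in degree $-2j$.

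(c) Let $E'$ be a point of $\oM_t\setminus M_t$ and $E$ a point of $M_t$. Their spectral curves have the same class and that of $E$ is integral, so they have no common component. For any line bundle $\ell$ on $Z$, purity and duality show that $R\Hom(E'\otimes\ell,E)$ is concentrated in degree $1$, of dimension $D^2<d$. Thus $\phi^L_t$ kills $(E'\otimes\ell)^{\boxtimes d}$, that is,
\[
\pi_!\bigl(\ell^{(d)}\otimes Li^*\Theta(E'^{\boxtimes d})\bigr)=0 .
\]
If $\ell$ is ample, then $\ell^{(d)}$ is $\pi$-ample. Taking all its powers gives $Li^*\Theta(E'^{\boxtimes d})=0$. Let $\partial$ be the union of the supports of these objects. It is closed, since $\oM_t\setminus M_t$ is proper. The fiber of $T$ at $t$ is built from coherent sheaves on $\oM_t\setminus M_t$, so $\partial$ has the required property.
\end{proof}

\section{Deforming $t$-structures}\label{sec:def}

Let $\cC$ be $D(M_R)$ or $\cS^\circ_R$. Write $\iota_*:\cC_t\to\cC$ for the functor from the special fiber, with adjoints $\iota^*$ and $\iota^!=\iota^*[-1]$. Let $\cC^{\mathrm{tor}}$ be the subcategory of objects killed by inverting $\hbar$. For $F\in\cC$ we put
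\[
F^\tau=F\otimes_RK/R\in\cC^{\mathrm{tor}},\qquad\text{so that}\qquad\iota^!F^\tau=\iota^*F .
\]
We identify $\cC_t$ with a derived category of twisted sheaves. In the first case we always do this by $\fF$. In the second we may use either the quotient stack $[U^d/S_d]$ or the Hilbert scheme $H$.

Call $N\in\cC^{\mathrm{tor}}$ \emph{cofinite} if $\iota^!N$ is a bounded coherent complex. (This does not depend on the choice just mentioned.) Call an object \emph{bounded} if some power of $\hbar$ kills it, and call a morphism an \emph{isogeny} if its cone is bounded.

\begin{lem}\label{lem:tstr}
Given such an identification, $\cC^{\mathrm{tor}}$ has a $t$-structure, compatible with filtered colimits, with the following properties.
\begin{itemize}
\item[(a)] The functor $\iota_*$ is $t$-exact, and identifies quasicoherent sheaves with the objects of the heart killed by $\hbar$. Writing $[\hbar]$ for the kernel of $\hbar$, there are exact sequences
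\begin{equation}\label{eq:les}
0\to H^{j-1}(N)/\hbar\to H^j(\iota^!N)\to H^j(N)[\hbar]\to0 .
\end{equation}
\item[(b)] It restricts to a bounded $t$-structure on cofinite objects. If $N$ is cofinite and in the heart, then $\hbar^nN$ is divisible for large $n$.
\item[(c)] A continuous $R$-linear functor which is $t$-exact on special fibers is $t$-exact on torsion objects.
\end{itemize}
\end{lem}

\begin{proof}
Take the $t$-structure generated by the compact objects $\iota_*G$, for $G$ a coherent sheaf. Then $N\ge0$ if and only if $\iota^!N\ge0$, and $\iota_*$ is right $t$-exact. For a sheaf $G$, the complex $\iota^!\iota_*G$ has cohomology $G$ in degrees $0$ and $1$. So $\iota_*$ is $t$-exact, and fully faithful on sheaves. The triangle $\iota_*\iota^!N\to N\xrightarrow{\hbar}N$ gives the rest of (a). The description of the two halves of the $t$-structure gives (c).

Each object $N$ of the heart is the union of the kernels of the powers of $\hbar$, so it vanishes if $N[\hbar]$ does. Together with \eqref{eq:les}, this shows that a cofinite object has finitely many nonzero cohomology objects, each cofinite. Its extreme truncations are killed by $\iota^!$, so vanish. If $N$ is cofinite and in the heart, the images of $\ker\hbar^n$ form an increasing chain which exhausts the coherent sheaf $N/\hbar$. So $N=\ker\hbar^n+\hbar N$ for large $n$, and then $\hbar^nN=\hbar^{n+1}N$.
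\end{proof}

Note that $N$ is a divisible object of the heart exactly when $\iota^!N$ is a sheaf, and then $\iota^!N=N[\hbar]$. Cofinite objects up to isogeny form a triangulated category, obtained by tensoring the morphisms with $K$, and the $t$-structure descends to it.

The two $t$-structures on $\cS^\circ_t$ are different. The next result says that noncommutativity removes the difference.

\begin{prop}\label{prop:loc}
On cofinite objects of $\cS^\circ_R$ up to isogeny, the $t$-structures defined by $[U^d/S_d]$ and by $H$ agree.
\end{prop}

\begin{proof}
The first-order deformation of $X_t$ over $R/\hbar^2$ has a class in the second Hochschild cohomology, whose value on an object is the obstruction to lifting that object. On an affine $V$, \'etale over $U$ and splitting $\alpha$, this is the class of the first-order star product given by a bivector. These bivectors glue to a bivector $b$ on $U$, and $b(p)$ is the obstruction to lifting the simple module at $p$.

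We claim that $b$ is nowhere zero. The simple module has $c_1=0$ and $\chi=r$. A lift of it would be a perfect object over $R/\hbar^2$ with zero restriction to $Q$. The determinant of that restriction can be computed from the exceptional collection, so by \eqref{eq:det} it is $q^r$. But $q^r$ is nontrivial over $R/\hbar^2$, since $k$ has characteristic $0$. This proves the claim.

Now let $N'$ be a divisible cofinite object of the heart defined by $[U^d/S_d]$. The sheaf $N'[\hbar]$ lifts to first order, namely to the kernel of $\hbar^2$. On $V^d$ it therefore lifts to a flat module over the star product given by $b_1+\dots+b_d$. By Gabber's theorem \cite{Ga}, each component of its support is coisotropic. No nonempty subvariety of a diagonal $\{z_j=z_l\}$ is coisotropic. Indeed, for local coordinates $x,y$ on $U$, the functions $x_j-x_l$ and $y_j-y_l$ vanish on it, while their bracket there is $2b(dx,dy)$. Thus $N'=0$ if $N'[\hbar]$ is supported on the diagonals.

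Finally, let $N$ be a divisible cofinite object of the heart defined by $H$. For the other $t$-structure, $H^j(\iota^!N)$ is supported on the diagonals when $j\ne0$. By \eqref{eq:les} and the previous paragraph, the divisible part of $H^j(N)$ vanishes, so $H^j(N)$ is bounded. Up to isogeny, one heart is therefore contained in the other. Bounded $t$-structures with nested hearts are equal.
\end{proof}

From now on we use the $t$-structure defined by $H$. By Proposition~\ref{prop:arinkin} and Lemma~\ref{lem:tstr}(c), the functor $\phi$ is $t$-exact on torsion objects. We also need two simple facts about the commutative side. A \emph{model} of a complex over $K$ is a coherent complex over $R$ with that generic fiber.

\begin{lem}\label{lem:models}
\begin{itemize}
\item[(a)] Let $F\in D^-_{\coh}(M_K)$. Suppose that for every torsion point, $F$ has a model $F_R$ such that $F_R^\tau$ is bounded. Then $F=0$.
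\item[(b)] The bounded cofinite objects of $D(M_R)$ are the objects $T^\tau=T[1]$, for $T\in D^b\coh M_R$ with $T_K=0$. For $F\in D^b\coh M_R$, the functor $(-)^\tau$ is bijective on maps from $T$ to $F$ and from $F$ to $T$. Every cofinite object isogenous to $F^\tau$ has the form $F'^\tau$ for a model $F'$ of $F_K$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $G$ be a cohomology sheaf of $F_R$ for the usual $t$-structure, modulo its $\hbar$-torsion. Then $G\otimes K/R$ is both bounded and divisible, so it is zero, and $G$ vanishes along $M_t$. Thus the closure of the support of $G_K$ misses $M_t$ for every torsion point $t$. There are infinitely many such points, so by Chevalley's theorem $G_K=0$.

(b) A bounded cofinite object is a finite extension of objects $\iota_*G[j]$ with $G$ coherent, which gives the first claim. There are no nonzero maps between $T$ and shifts of $F_K$ in either direction, which gives the second. An isogeny $N\to F^\tau$ has cone $T^\tau$ for some $T$, and we take $F'$ to be the fiber of the corresponding map $F\to T$.
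\end{proof}

\section{The automorphic category}\label{sec:aut}

Let $N\in\fgmod\bA_K$, and let $t$ be a torsion point. Choose a finitely generated $R$-lattice $N_R\subset N$, and abbreviate $(\sh N_R)^\tau$, taken in $\cS^\circ_R$, to $N^\tau$. This object is cofinite, and well defined up to isogeny. By Lemma~\ref{lem:noeth}, $\iota^!N^\tau$ is a sheaf on $[U^d/S_d]$. By Proposition~\ref{prop:loc}, $N\mapsto N^\tau$ is therefore an exact functor to the heart defined by $H$, up to isogeny.

A \emph{specialization} of $N$ at $t$ is a twisted coherent sheaf on $H$ of the form $N'[\hbar]$, where $N'$ is a divisible cofinite object of the heart isogenous to $N^\tau$. Specializations exist, by Lemma~\ref{lem:tstr}(b). If $\Theta\sh(N_R/\hbar)$ happens to be a sheaf, then it is one of them.

Say that an object $N'$ of the heart \emph{vanishes} on an open subset of $H$ if $N'[\hbar]$ does. Equivalently, $N'$ is a union of finite extensions of sheaves vanishing there. This condition is stable under subquotients, extensions and unions. Call $N'$ \emph{negligible} if $\hbar^nN'$ vanishes near $Y$ for some $n$. Negligible objects form a Serre subcategory which contains the bounded ones.

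\begin{defn}\label{def:aut}
Let $\cN\subset\fgmod\bA_K$ be the Serre subcategory of modules $N$ such that $N^\tau$ is negligible at every torsion point. Equivalently, all specializations of $N$ vanish near $Y$.

A module \emph{descends} if at every torsion point it has a specialization which, near $Y$, is isomorphic to $i_*\pi^*G$ for some $G\in\coh(J,\beta)$. The \emph{automorphic category} $\Aut_d$ is the full subcategory of $\fgmod\bA_K/\cN$ consisting of the objects isomorphic to modules that descend.
\end{defn}

\begin{rem}
The gerbe $\beta$ and the twisted pullback $\pi^*$ were defined in Proposition~\ref{prop:arinkin} using only the spectral curves. Thus $\Aut_d$ depends only on $\bA$ and the linear system $|D|$. It is not yet clear that $\Aut_d$ is abelian.
\end{rem}

\section{The equivalence}\label{sec:equiv}

Let $\Ind\cN$ be the category of modules all of whose finitely generated submodules lie in $\cN$. The noetherian objects of $\Mod\bA_K/\Ind\cN$ form the category $\fgmod\bA_K/\cN$. For $F\in D(M_K)$, let $h^j(F)$ be the image of the module $H^j(\Phi F)$ in this quotient. The functors $h^j$ are cohomological and commute with direct sums.

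\begin{lem}\label{lem:kill}
The functor $\Phi^L$ kills every complex with cohomology in $\Ind\cN$. If $h^j(F)=0$ for all $j$, then $F=0$.
\end{lem}

\begin{proof}
Let $N\in\cN$. At a torsion point, $N^\tau$ is isogenous to a divisible object $N'$ which vanishes near $Y$. Then $\iota^!\phi^LN'=\pi_!Li^*(N'[\hbar])=0$, so $\phi^LN'=0$, and $(\Phi^LN_R)^\tau$ is bounded. By Lemma~\ref{lem:models}(a), $\Phi^LN=0$. The first claim follows, since $\Phi^L$ is continuous and is right $t$-exact for the usual $t$-structures.

Let $G$ be one of the compact generators of $\cS$ given by the exceptional collection. By Lemma~\ref{lem:noeth}, the cone of $\Phi^L\Gamma_*G\to\phi^LG$ lies in $D^-_{\coh}(M_R)$ and has zero special fiber, for every torsion point. It therefore vanishes over $K$. By continuity, $\Phi^L\Phi\cong\phi^L\phi$ over $K$. The second claim now follows from the first and Lemma~\ref{lem:cons}.
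\end{proof}

The next result is the link between the generic point and the torsion points.

\begin{prop}\label{prop:comp}
Let $F\in D^b\coh M_K$. There is a map $G\to\Phi F$, with $G\in D^b\fgmod\bA_K$, whose cone has cohomology in $\Ind\cN$. For every torsion point and every model $F_R$, there is a model $G_R$ such that the induced map $(\sh G_R)^\tau\to\phi(F_R^\tau)$ is an isomorphism near $Y$. In particular:
\begin{itemize}
\item[(a)] The objects $h^j(F)$ are noetherian, and almost all are zero.
\item[(b)] We have $h^j(F)=0$ if and only if $H^j(F_R^\tau)$ is bounded at every torsion point.
\end{itemize}
\end{prop}

\begin{proof}
Extend $F$ to $\overline F\in D^b\coh\oM_K$, and put $G=\Gamma_*\overline\phi\,\overline F$. By Lemma~\ref{lem:noeth}, this lies in $D^b\fgmod\bA_K$. Up to a shift, the cone of $G\to\Phi F$ is obtained by applying $\Gamma_*\overline\phi$ to the local cohomology of $\overline F$ along $\oM\setminus M$. That complex has finitely many cohomology sheaves, each a union of coherent sheaves $T$ supported on $\oM\setminus M$. Extend such a $T$ over $R$. By Lemmas~\ref{lem:noeth} and~\ref{lem:fiber}(c), the cohomology of $(\sh\Gamma_*\overline\phi T)^\tau$ vanishes outside $\partial$. As this holds at every torsion point, $\Gamma_*\overline\phi T$ has cohomology in $\cN$. This proves the first claim and (a).

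Given $F_R$, glue it to $\overline F$ and extend the result to $\oM_R$. This defines $G_R$. The same argument over $R$ shows that $(\sh G_R)^\tau\to\phi(F_R^\tau)$ is an isomorphism outside $\partial$. Hence $(H^jG)^\tau$ agrees with $\phi H^j(F_R^\tau)$ modulo negligible objects. For $N$ in the heart on $M_R$, exactness of $\phi$ gives
\[
(\hbar^n\phi N)[\hbar]=i_*\pi^*\bigl((\hbar^nN)[\hbar]\bigr).
\]
So $\phi N$ is negligible exactly when $N$ is bounded, which gives (b).
\end{proof}

\begin{thm}\label{thm:heart}
There is a bounded $t$-structure on $D^b\coh M_K$ for which $F\le0$ (respectively $F\ge0$) if and only if $h^j(F)=0$ for all $j>0$ (respectively $j<0$). Its heart $\cH$ is noetherian and independent of $d$. Every object of $\cH$ is a quotient of a finite sum of the bundles $W_n$, and $D^b\cH\cong D^b\coh M_K$.
\end{thm}

\begin{proof}
Consider the $t$-structure on $D(M_K)$ generated by the compact objects $W_n$. For it, $F\ge0$ means that $\Phi F$ lies in degrees $\ge0$, so $h^j(F)=0$ for $j<0$. By Lemma~\ref{lem:fiber}(a), $W_n^\tau$ lies in the heart at every torsion point. By Proposition~\ref{prop:comp}(b), $h^j(W_n)=0$ for $j\ne0$. It follows that $h^j(F)=0$ for $j>0$ whenever $F\le0$. Thus $h^j(F)$ is $h^0$ of the $j$-th cohomology object of $F$. By Lemma~\ref{lem:kill}, $h^0$ is exact and conservative on the heart, and the $t$-structure has the stated description on all of $D(M_K)$. In particular, the $W_n$ lie in the heart.

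We must show that truncation preserves $D^b\coh M_K$. By Proposition~\ref{prop:comp}(a), it suffices to show that an object $F$ of the heart is perfect if $h^0(F)$ is noetherian. Finitely many elements of $H^0(\Phi F)$ generate $h^0(F)$, and they give an epimorphism to $F$ from a finite sum of bundles $W_n$. The kernel again has noetherian $h^0$. Iterating, we obtain triangles
\[
F'_N[N]\to F_N\to F\to F'_N[N+1]
\]
with $F_N$ perfect and $F'_N$ in the heart.

Objects of the heart lie in degrees $\le0$ for the usual $t$-structure, because the $W_n$ do. They are also bounded below for it. Indeed, the $W_n$ generate $D(M_K)$ by Lemma~\ref{lem:kill}, so a perfect generator is obtained from finitely many of them by cones and summands. The maps from that generator to an object of the heart therefore lie in a range of degrees bounded below. Since quasicoherent sheaves on $M_K$ have finite homological dimension, the map $F\to F'_N[N+1]$ vanishes for large $N$. So $F$ is a summand of $F_N$, as required.

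The heart $\cH$ is noetherian because $h^0$ is exact and conservative. It is independent of $d$ by Propositions~\ref{prop:comp}(b) and~\ref{prop:arinkin}.

For the last claim, it suffices to show that any map $\xi:F\to F'[j]$, with $F,F'\in\cH$ and $j>0$, is killed by an epimorphism onto $F$. The induced map $H^0(\Phi F)\to H^j(\Phi F')$ has its target in $\Ind\cN$. Hence finitely many elements of its kernel generate $h^0(F)$. They give an epimorphism $\bigoplus W_{n}\to F$ which kills $\xi$.
\end{proof}

By Proposition~\ref{prop:comp}(b), the functor $F\mapsto F_R^\tau$ is $t$-exact up to isogeny. By Lemmas~\ref{lem:tstr}(b) and~\ref{lem:models}(b), every $F\in\cH$ has a \emph{flat} model, that is, one for which $\fF\iota^*F_R$ is a sheaf.

\begin{thm}\label{thm:aut}
The functor $h^0:\cH\to\fgmod\bA_K/\cN$ is exact and fully faithful, and its essential image is $\Aut_d$.
\end{thm}

\begin{proof}
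Let $F\in\cH$, and apply Proposition~\ref{prop:comp} to a flat model. Near $Y$, the object $(\sh G_R)^\tau$ is then concentrated in degree $0$ and divisible, and the kernel of $\hbar$ on it is $i_*\pi^*\fF\iota^*F_R$. So the divisible part of its $H^0$ gives a specialization of $H^0G$ of the required form. Thus $h^0(F)\in\Aut_d$.

For $N\in\fgmod\bA_K$, let $\Psi N$ be the degree $0$ cohomology of $\Phi^LN$ for the new $t$-structure. A finite free presentation of $N$ exhibits $\Psi N$ as a cokernel in $\cH$. For $F\in\cH$, adjunction gives $\Hom(\Psi N,F)=\Hom(N,H^0\Phi F)$. By Lemma~\ref{lem:kill}, $\Phi F$ is right orthogonal to $\Ind\cN$, and it lies in degrees $\ge0$. So $\Hom$ and $\Ext^1$ from $\Ind\cN$ to $H^0\Phi F$ vanish. Hence $\Psi$ induces a left adjoint of $h^0$.

We claim that the unit $N\to h^0(\Psi N)$ is an isomorphism if $N$ descends. Fix a torsion point, and let $N'$ be a divisible object isogenous to $N^\tau$ with $N'[\hbar]\cong i_*\pi^*G$ near $Y$. Then $\iota^!\phi^LN'=\pi_!Li^*i_*\pi^*G$. By Lemma~\ref{lem:fiber}(b) and \eqref{eq:les}, the object $\phi^LN'$ has no cohomology in positive degrees or in degree $-1$. Moreover, $N'':=H^0(\phi^LN')$ is divisible, with $N''[\hbar]=G$. The unit $N'\to\phi N''$ is thus an isomorphism on kernels of $\hbar$ near $Y$. Since $N'$ is divisible, its kernel and cokernel vanish near $Y$.

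Up to isogeny, $N''$ is $(\Psi N)_R^\tau$. Indeed, a presentation of $N$ exhibits both as the same cokernel, because $(-)^\tau$ is exact on both sides and $\phi^L$ is right $t$-exact. So the map $N^\tau\to\phi((\Psi N)_R^\tau)$ is an isomorphism modulo negligible objects.

Now apply Proposition~\ref{prop:comp} to $\Psi N$, obtaining a complex $G'$. Let $N^+\subset H^0(\Phi\Psi N)$ be the submodule generated by the images of $N$ and $H^0G'$. It represents $h^0(\Psi N)$, and the map $(N^+)^\tau\to\phi((\Psi N)_R^\tau)$ is also an isomorphism modulo negligible objects. Hence so is $N^\tau\to(N^+)^\tau$, at every torsion point. The kernel and cokernel of $N\to N^+$ therefore lie in $\cN$, which proves the claim.

It follows that $\Aut_d$ is the essential image of $h^0$. For $F\in\cH$, the claim and the triangle identity show that $h^0$ takes the counit $\Psi h^0(F)\to F$ to an isomorphism. Since $h^0$ is conservative, the counit is an isomorphism, so $h^0$ is fully faithful.
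\end{proof}

For a closed point $E$ of $M_K$, the complex $\Phi\sO_E$ is the module $\Gamma_*E^{\boxtimes d}$ in degree $0$, by (R3). So $\sO_E\in\cH$, and $h^0(\sO_E)=E^{\boxtimes d}$. Together with Theorems~\ref{thm:heart} and~\ref{thm:aut}, this proves Theorem~\ref{thm:main}(a).

\section{The semiclassical limit}\label{sec:limit}

Fix a torsion point $t$. We use the heart $\cH$ on the generic fiber of $D^b\coh M_R$, and the heart $\coh(J,\beta)$ on the special fiber.

\begin{prop}\label{prop:glue}
Declare that $F\le0$ if $F_K\le0$ and $\iota^*F\le0$, and that $F\ge0$ if $F_K\ge0$ and $\iota^!F\ge0$. This defines a bounded $t$-structure on $D^b\coh M_R$. Inverting $\hbar$ in its heart gives $\cH$, and the objects of the heart killed by $\hbar$ form $\coh(J,\beta)$.
\end{prop}

\begin{proof}
Suppose that $F\le0$ and $F'\ge1$. Then $R\Hom(F,F')\otimes K$ lies in degrees $\ge1$, so $\Hom(F,F')$ is a torsion module. Also $R\Hom(F,F')\otimes^Lk=R\Hom(\iota^*F,\iota^*F')$ lies in degrees $\ge0$, so $\Hom(F,F')$ is torsion-free. Hence it is zero.

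Now let $F$ be arbitrary. By Lemmas~\ref{lem:tstr}(b) and~\ref{lem:models}(b), the truncation $(F_K)_{\le0}$ has a model $F_1$ such that $F_1^\tau\le0$ and $H^0(F_1^\tau)$ is divisible. By \eqref{eq:les}, $F_1\le0$. After multiplication by a power of $\hbar$, the natural map over $K$ extends to a map $F_1\to F$. Let $F_2$ be its cone.

The cohomology of $F_2^\tau$ in degrees $\le0$ is bounded. By Lemma~\ref{lem:models}(b), there is a map $T\to F_2$, with $T_K=0$, which identifies $T^\tau$ with $(F_2^\tau)_{\le-1}$. Then $T\le0$. The cone $F_3$ of this map has $F_3^\tau\ge0$, so $\iota^*F_3\ge0$, and $F_3\ge1$. The fiber of $F\to F_3$ is an extension of $T$ by $F_1$, so is $\le0$. This gives the $t$-structure, which is clearly bounded.

Passing to the generic fiber is $t$-exact and tensors morphisms with $K$. On objects with $F_K=0$, we recover the $t$-structure of Lemma~\ref{lem:tstr}. The last sentence follows.
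\end{proof}

With Proposition~\ref{prop:arinkin}, this proves Theorem~\ref{thm:main}(b). An object of the heart is flat in the sense of Section~\ref{sec:equiv} exactly when $\hbar$ is injective on it, and we saw that flat models exist. Next, $W_1$ is flat, and its special fiber is a nonzero twisted vector bundle on the irreducible quasiprojective variety $J$. Any $G\in\coh(J,\beta)$ is therefore a quotient of a subsheaf of a sum of copies of that bundle. The preimage of this subsheaf in the corresponding sum of copies of $W_1$ is flat, and maps onto $G$.

It remains to compute the bivector $b_J$ of the deformation. Its value at $a\in J$ is the obstruction, in $\Ext^2(\sO_a,\sO_a)=\wedge^2T_aJ$, to lifting $\sO_a$ to first order. Since $\phi$ is $R$-linear, it takes this class to the obstruction to lifting $i_*\pi^*\sO_a$, a line bundle on $P=\pi^{-1}(a)$.

Compare the images of these classes in $H^0(P,\wedge^2N_{P/H})$. The first gives $b_J(a)$, through the inclusion $T_aJ\otimes\sO_P=N_{P/Y}\subset N_{P/H}$. The second gives the image of the bivector of the deformation of $H$. On reduced subschemes that bivector is $b_1+\dots+b_d$, with $b$ as in the proof of Proposition~\ref{prop:loc}. So $b_J$ is the symplectic reduction along $Y$ of the Poisson structure induced by $b$ on the Hilbert scheme.

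We showed that $b$ is nowhere zero. It is therefore a unit on $U$ times the Poisson structure of $Z$ that vanishes on $Q'$. A unit on $U$ is constant along each spectral curve, so it gives a unit on the affine space $B$. Since the spectral curves sweep out a dense subset of $U$, the unit is constant. Finally, the symplectic form of $J$ is the one whose pullback to $Y$ is the restriction of the form on the Hilbert scheme. (This is its usual description by separated variables; see \cite{Hu}.) This completes the proof of Theorem~\ref{thm:main}.

\section{Open problems}

The main remaining part of Rains's conjecture is the two-parameter family. Our construction suggests a candidate: replace $\bA$ by the deformation of $\Sym^dX_q$ given by elliptic double affine Hecke algebras \cite{R2}, and perform the same reduction. One would first need to understand those algebras at torsion steps as well as we understand $\bA$.

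We used that the step is generic in two places. The torsion points must be Zariski dense, and Gabber's theorem needs characteristic $0$. For a step defined over a number field, or for ordinary difference equations, one would specialize to finite characteristic instead, and a different proof of Proposition~\ref{prop:loc} would be needed. For resonant singularities the spectral curves become reducible, and the statement itself presumably needs to be changed.

Finally, we expect that a module descends as soon as its specializations are supported on $Y$ near $Y$, in analogy with the fact that connections on projective space are trivial. This would define $\Aut_d$ by a support condition alone.

\end{document}
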